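# On the uniqueness of spherical Plateau solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M=\Gamma\backslash X$ be a closed, oriented real, complex or quaternionic hyperbolic manifold of dimension $n\ge3$. The spherical Plateau problem asks for cycles of least volume representing the fundamental class of $M$ in the quotient of the unit sphere of $\ell^2(\Gamma)$ by $\Gamma$. Minimizing sequences have subsequential limits as integral current spaces. In the real hyperbolic case, Song determined the length metric of such a limit and conjectured that the limit itself is unique. I prove this conjecture, in all three geometries: every minimizing sequence converges to $M$ with the distance $\arccos\Xi(d_M)$, where $\Xi$ is the spherical function of Harish-Chandra. I also determine the equivariant immersions of least volume into the unit sphere of any tempered representation of $\Gamma$. Both results come from a uniqueness theorem for maps whose energy density takes a prescribed critical value.

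## 0. Introduction

To know the metric induced on a minimal submanifold is, in general, not to know the submanifold. When the ambient space is a sphere, the metric fixes the energy density of the inclusion, and one is left to ask how many harmonic maps share that density.

Bryant [Br2] studied this question for maps out of a space form of dimension $n$ and curvature $\kappa>0$. A harmonic map of constant energy density $\lambda$ is a vector-valued eigenfunction of constant length, and it satisfies a sequence of divergence identities. When $\lambda=m(m+n-1)\kappa$, one of these makes a sum of squares vanish. The map then satisfies a linear total differential system, whose solutions are known.

The argument in this note formally resembles that mechanism with $\kappa=-1$ and $m=-\frac12(n-1)$, for maps into a Hilbert sphere. Let me describe the scalar case first. If $B$ is a Busemann function on real hyperbolic space and $h=n-1$, then every function $\psi$ satisfies
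$$
|d\psi|^2-\tfrac14h^2\psi^2=\bigl|d\psi+\tfrac12h\,\psi\,dB\bigr|^2-\tfrac12h\operatorname{div}(\psi^2\nabla B).\tag1
$$
This classical identity gives McKean's bound $\frac14h^2$ for the bottom of the spectrum [Mc]. No square-integrable function attains the bound. However, a *sequence* which nearly attains it nearly solves a first order system. After summing over a lattice, the solutions of this system are described by a measure on the sphere at infinity, and prescribing the length of the map determines the measure.

In §1, this is made into a uniqueness theorem for equivariant maps into the regular representation. An essential feature is that the conclusion is uniform over all pairs of points, however far apart.

In §2, I apply it to the spherical Plateau problem. Besson, Courtois and Gallot [BCG] computed the least volume in this problem. Song [S2] proved that, for a real hyperbolic manifold, every limit of a minimizing sequence is *intrinsically* a rescaled copy of the manifold. He conjectured that the limit is unique as a metric space with a current ([S2], and [S1, Question 8]). Theorem 2 proves this and identifies the limit.

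In §3, I treat immersions which attain the least volume. For surface groups, Caniato, Li and Song [CLS] showed that these are extrinsically rigid. They did so by extending to the Hilbert sphere the classification of minimal surfaces of constant curvature due to Calabi, Kenmotsu and Bryant [Br1]. I prove rigidity in dimensions $n\ge3$, and show that the local problem is then no longer rigid, so that a different argument is needed.

## 1. Maps of critical energy density

### 1.1. Notation

Let $(X,g)$ be a real, complex or quaternionic hyperbolic space of real dimension $n$, whose largest sectional curvature is $-1$ (the complex and quaternionic lines being counted as real hyperbolic spaces). Fix $o\in X$. For $\eta\in\partial X$, let $B_\eta$ be the Busemann function which vanishes at $o$ and decreases towards $\eta$. Each tangent space carries $q=0,1$ or $3$ orthogonal complex structures $I_k$, and
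$$
|dB_\eta|=1,\qquad \nabla dB_\eta=g-dB_\eta^2+\sum_{k=1}^q(dB_\eta\circ I_k)^2 .\tag1
$$
By homogeneity, each covariant derivative of $dB_\eta$ is bounded, uniformly in $\eta$. Set
$$
h=\operatorname{div}\nabla B_\eta=n+q-1,\qquad \lambda_0=\tfrac14h^2,\qquad c=\sqrt{\lambda_0/n}.
$$

Let $\sigma_x$ be the image on $\partial X$ of the round probability measure on the unit sphere at $x$. Its density with respect to $\sigma_o$ is $e^{-hB_\eta(x)}$. The *Poisson map*
$$
\Phi(x)=e^{-hB_\eta(x)/2}\in L^2(\partial X,\sigma_o)
$$
takes values in the unit sphere and satisfies $\Delta\Phi=\lambda_0\Phi$, where $\Delta$ is the non-negative Laplacian. The inner product $(\Phi(x),\Phi(y))$ is invariant under isometries of $X$, so it has the form $\Xi(d(x,y))$.

The function $\Xi$ is a positive radial eigenfunction. The radial equation shows that it is strictly decreasing and that $\Xi(r)=1-\frac12c^2r^2+O(r^4)$. In particular, $\Phi$ embeds $(X,c^2g)$ isometrically. For real hyperbolic $3$-space, $\Xi(r)=r/\sinh r$.

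Let $M=\Gamma\backslash X$ be a closed, oriented manifold. Fix a separable real Hilbert space $\mathcal K\neq0$ and let $\Gamma$ act on $\mathcal H=\ell^2(\Gamma,\mathcal K)$ by left translation. The $\gamma$-component of $u\in\mathcal H$ will be written $u_\gamma$. The norm $|dF|$ is always the Hilbert–Schmidt norm.

**Theorem 1.** *Let $F_i:X\to\mathcal H$ be smooth, equivariant and uniformly Lipschitz. Suppose that $|F_i|\to1$ uniformly and that*
$$
\limsup_{i\to\infty}\int_M|dF_i|^2\le\lambda_0\operatorname{Vol}(M).
$$
*Then*
$$
\sup_{x,y\in X}\bigl|\,(F_i(x),F_i(y))-\Xi(d(x,y))\,\bigr|\longrightarrow0 .
$$

The proof occupies the next three subsections.

### 1.2. The divergence identity

Fix $\xi\in\partial X$. Let $\mathbf B(x)$ be the operator on $\mathcal H$ which multiplies the $\gamma$-component by $B_{\gamma\xi}(x)$. It is smooth in $x$ and has norm at most $d(o,x)$. For a smooth equivariant map $F$, put
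$$
\mathcal DF=dF+\tfrac12h\,(d\mathbf B)F,\qquad V=\sum_\gamma|F_\gamma|^2\,\nabla B_{\gamma\xi}.
$$
Both $|\mathcal DF|$ and $V$ are $\Gamma$-invariant. Expanding the square gives
$$
|dF|^2-\lambda_0|F|^2=|\mathcal DF|^2-\tfrac12h\operatorname{div}V,
$$
and hence
$$
\int_M|\mathcal DF|^2=\int_M\bigl(|dF|^2-\lambda_0|F|^2\bigr).\tag2
$$
Under the hypotheses of the theorem, it follows that $\mathcal DF_i\to0$ in $L^2(M)$.

### 1.3. Integrating the system

Set $w_i=e^{h\mathbf B/2}F_i$, so that $dw_i=e^{h\mathbf B/2}\mathcal DF_i$. On any fixed ball, the $w_i$ are uniformly Lipschitz and $dw_i\to0$ in $L^2$. By the Poincaré inequality, their oscillation on the ball tends to zero. Thus
$$
F_i(x)-e^{-h\mathbf B(x)/2}F_i(o)\longrightarrow0\tag3
$$
uniformly on compact sets.

Define measures on $\partial X$ by
$$
\mu_{i,x}=\sum_\gamma|F_i(x)_\gamma|^2\,\delta_{\gamma\xi}.
$$
They depend equivariantly on $x$. Let $\mu$ be a weak limit of a subsequence of the $\mu_{i,o}$. Along this subsequence, (3) gives
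$$
(F_i(x),F_i(y))\longrightarrow\int e^{-h(B_\eta(x)+B_\eta(y))/2}\,d\mu(\eta)\tag4
$$
uniformly on compact sets. Putting $x=y$ shows that
$$
\int e^{-hB_\eta(x)}\,d\mu(\eta)=1\qquad\text{for all }x.\tag5
$$

This forces $\mu=\sigma_o$. Indeed, write $r\zeta$ for the point at distance $r$ from $o$ in the direction $\zeta\in\partial X$. By (1), or by two-point homogeneity, $B_\eta(r\zeta)=B_\zeta(r\eta)$. For a continuous function $f$ on $\partial X$, evaluate (5) at $r\zeta$ and integrate against $f(\zeta)\,d\sigma_o(\zeta)$. The result is
$$
\int f\,d\sigma_o=\int\Bigl(\int f\,d\sigma_{r\eta}\Bigr)d\mu(\eta).
$$
As $r\to\infty$, the measure $\sigma_{r\eta}$ tends to $\delta_\eta$, so the right side tends to $\int f\,d\mu$.

Consequently, no subsequence is needed, and the limit in (4) is $\Xi(d(x,y))$. Since $M$ is compact, the conclusion of the theorem holds on each set $\{d(x,y)\le R\}$. Also, by (3),
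$$
\mu_{i,x_i}\to\sigma_x\ \text{ weakly whenever }x_i\to x.\tag6
$$

### 1.4. Distant points

Let $d(x,y)\ge R$ and $\eta\in\partial X$. Along the geodesic from $x$ to $y$, let $\theta$ be the angle between the velocity and the direction of $\eta$. The derivative of $B_\eta$ along the geodesic is $-\cos\theta$, so (1) gives $\theta'\ge\sin\theta$. Thus $\tan(\theta/2)$ grows by a factor of at least $e^R$. It follows that one of the angles $\angle_x(y,\eta)$ and $\angle_y(x,\eta)$ is at most $a=2e^{-R/2}$.

Let $E_x$ and $E_y$ be the two closed caps in $\partial X$ so defined. They cover $\partial X$. Split the sum defining the inner product according to which cap contains $\gamma\xi$. The Cauchy–Schwarz inequality gives
$$
|(F_i(x),F_i(y))|\le\mu_{i,x}(E_x)^{1/2}\,|F_i(y)|+|F_i(x)|\,\mu_{i,y}(E_y)^{1/2}.
$$

Let $\omega(a)$ be the normalized area of a cap of radius $a$ in $S^{n-1}$. In estimating $\mu_{i,x}(E_x)$, equivariance allows me to keep $x$ in a compact set, and likewise for $y$ in estimating $\mu_{i,y}(E_y)$. So (6) gives
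$$
\limsup_{i\to\infty}\ \sup_{d(x,y)\ge R}|(F_i(x),F_i(y))|\le2\,\omega(a)^{1/2}.
$$
The same splitting, applied to $\Phi$, gives $\Xi(R)\le2\omega(a)^{1/2}$. Since $\omega(a)\to0$ as $R\to\infty$, Theorem 1 follows.

## 2. The spherical Plateau problem

### 2.1. Song's work

From now on, $n\ge3$. Let $\mathcal S$ be the unit sphere of $\mathcal H$. Song's problem is the case $\mathcal K=\mathbb R$. The group $\Gamma$ acts freely and properly on $\mathcal S$, and $\mathcal S/\Gamma$ is a Riemannian Hilbert manifold which is a $K(\Gamma,1)$. Its distance function is
$$
d([u],[v])=\arccos\ \sup_{\gamma}\,(u,\gamma v).\tag1
$$

Consider the compactly supported integral $n$-cycles in $\mathcal S/\Gamma$, in the sense of [AK], which represent the fundamental class of $M$. These include the images of smooth maps $M\to\mathcal S/\Gamma$ inducing the identity on $\Gamma$. A sequence $C_i$ of such cycles is *minimizing* if the masses $\mathbf M(C_i)$ tend to their infimum.

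With the distance (1), each $C_i$ is an integral current space. A *spherical Plateau solution* is a limit of a minimizing sequence in the intrinsic flat topology [SW]. By Wenger's theorem [W], a sequence of cycles with bounded mass and diameter has a convergent subsequence, so solutions exist.

Song showed that, when $X$ is real hyperbolic, any solution becomes $(M,c^2g)$ on passing to the associated length metric. This does not determine its distance function. One difficulty is that the elements $\gamma$ which matter in (1) might go to infinity with $i$. That is the reason for the uniformity in Theorem 1.

Put
$$
d_*(x,y)=\arccos\Xi\bigl(d_M(x,y)\bigr),\qquad x,y\in M.
$$
This is the spherical distance between the corresponding $\Gamma$-orbits in $\Phi(X)$. It is bi-Lipschitz to $d_M$, and its length metric is $c\,d_M$.

**Theorem 2.** *Let $M$ be a closed, oriented real, complex or quaternionic hyperbolic manifold of dimension $n\ge3$. Every minimizing sequence converges, in the intrinsic flat topology, to $(M,d_*,[M])$. In particular, the spherical Plateau solution of $M$ is unique.*

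The plan is to replace the cycles by maps satisfying the hypotheses of Theorem 1.

### 2.2. The barycenter

The construction in this subsection is that of [BCG]. The observation that the barycenter is Lipschitz near almost calibrated points is also used in [S2].

For $u\in\mathcal S$, let $\nu_u=\sum_\gamma|u_\gamma|^2\sigma_{\gamma o}$. This probability measure has no atoms, so the function $x\mapsto\int B_\eta(x)\,d\nu_u$ is proper and strictly convex [BCG]. Let $b(u)$ be its minimum point. At $b(u)$, set
$$
H_u=\int dB_\eta^2\,d\nu_u,\qquad K_u=\int\nabla dB_\eta\,d\nu_u=I-H_u-\sum_kI_kH_uI_k .
$$
Then $\operatorname{tr}H_u=1$ and $0<I-H_u\le K_u\le2I$. By the implicit function theorem, $b:\mathcal S\to X$ is smooth. It is equivariant, so it induces a homotopy equivalence $b:\mathcal S/\Gamma\to M$.

Differentiating the equation $\int dB_\eta\,d\nu_u=0$ gives $db=-2K_u^{-1}A_u$, where
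$$
(A_u^*Y)_\gamma=\Bigl(\int dB_\eta(Y)\,d\sigma_{\gamma o}\Bigr)u_\gamma .
$$
By the Cauchy–Schwarz inequality, $A_uA_u^*\le H_u$.

I will use the following inequality [BCG, Appendix B]. If $n\ge3$, if $H$ is symmetric and non-negative with trace $1$, and if $K=I-H-\sum I_kHI_k$ is positive, then
$$
\frac{(\det H)^{1/2}}{\det K}\le\Bigl(\frac{\sqrt n}{h}\Bigr)^n,\tag2
$$
with equality only for $H=I/n$.

**Lemma 1.** *Let $J$ be the signed Jacobian of $b$ on an oriented $n$-plane $\tau$ tangent to $\mathcal S$ at $u$. Then $|J|\le c^{-n}$. Along any sequence with $J\to c^{-n}$, one has $\det K_u\to(h/n)^n$, and the singular values of $db|_\tau$ tend to $c^{-1}$.*

*Proof.* The bound follows from (2) and the formula for $db$.

Let $1-t$ be the largest eigenvalue of $H_u$. Since $K_u\ge I-H_u$, the left side of (2) is at most
$$
t^{-1}\Bigl(\frac t{n-1}\Bigr)^{(n-1)/2}(1-t)^{1-n}.
$$
As $t\to0$, this tends to $0$ if $n\ge4$. If $n=3$, it tends to $\frac12$, which is less than $(\sqrt3/2)^3$. So $t$ stays away from zero when $J\to c^{-n}$.

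By compactness and the case of equality in (2), it follows that $H_u\to I/n$ and $K_u\to(h/n)I$. Finally, the restriction $A$ of $A_u$ to $\tau$ satisfies $AA^*\le H_u$, and the ratio of the determinants of these two operators tends to $1$. Hence $AA^*\to I/n$. $\square$

Choose a smooth function $\chi$ of $\det K_u$, with values in $[0,1]$, which vanishes when $\det K_u\le\frac14(h/n)^n$ and equals $1$ when $\det K_u\ge\frac12(h/n)^n$. On the support of $\chi$, the operator $K_u^{-1}$ is bounded, and hence so is $db$. Since $|d(\det K_u)|\le C(1+\|db\|)$, the differential $d\chi$ is bounded on all of $\mathcal S$. Here and below, $C$ without a subscript denotes a constant depending only on $M$ and on fixed choices.

Any admissible cycle satisfies $b_\#C_i=[M]$, so its mass is at least $c^n\operatorname{Vol}(M)$. This bound is the infimum. To see this, take $s>h$ and the equivariant Lipschitz map with components $e^{-s\,d(x,\gamma o)/2}$. After normalization to unit length, its energy density is at most $s^2/4$. Its volume is therefore at most $(s^2/4n)^{n/2}\operatorname{Vol}(M)$.

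### 2.3. Reduction to maps

**Lemma 2.** *Let $C_i$ be minimizing, with mass measures $m_i$. There are Borel sets $G_i\subset\operatorname{spt}C_i$, whose complements have $m_i$-measure tending to zero and on which $\chi=1$, such that*
$$
(u,v)-\Xi\bigl(d(b(u),b(v))\bigr)\longrightarrow0
$$
*uniformly over all $u,v\in\mathcal S$ lying above $G_i$.*

*Proof.* The current $C_i$ is carried by a rectifiable set, with oriented tangent planes $\tau$ and positive integer multiplicity $\theta$ [AK, §9]. I use the same notation for its lift to $\mathcal S$. The map $b$ is proper on the support of the lift.

Since $b_\#C_i=[M]$, one has $b_*(J\,m_i)=\operatorname{vol}$. Thus
$$
\epsilon_i=\int(c^{-n}-J)\,dm_i=c^{-n}\mathbf M(C_i)-\operatorname{Vol}(M)\longrightarrow0 .
$$
Call a point *good* if $J\ge(1-\sqrt{\epsilon_i})c^{-n}$ there, and let $m_i'$ be the restriction of $m_i$ to the remaining points. The total mass of $m_i'$ on $\mathcal S/\Gamma$ is at most $c^n\sqrt{\epsilon_i}$. By Lemma 1, for large $i$, one has $\chi=1$ and $d\chi=0$ at good points.

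Define an equivariant, locally integrable map $U_i:X\to\mathcal H$ by summing over the fibers of $b$ in the rectifiable set:
$$
U_i(x)=\sum_{b(u)=x}\theta(u)\,\operatorname{sgn}J(u)\,\chi(u)\,u .
$$
By the area formula, $U_i\operatorname{vol}=b_*(\chi\,u\,J\,m_i)$. I will show that $U_i$ has bounded variation, in the manner of the slicing estimate of [AK, §7].

Let $Z_u:T_{b(u)}X\to\tau$ be the adjugate of $db|_\tau$, so that $db\circ Z_u=J\cdot I$. Put
$$
D_u=\chi\,Z_u+u\otimes(d\chi\circ Z_u).
$$
Let $Y$ be a smooth, compactly supported vector field on $X$, and let $e\in\mathcal H$. Apply $\partial C_i=0$ to the form $\chi\,(u,e)\,b^*(Y\lrcorner\operatorname{vol})$. Since $e$ is arbitrary, this gives
$$
-\int_XU_i\operatorname{div}Y=\int D_u\bigl(Y(b(u))\bigr)\,dm_i(u).\tag3
$$

The function $|D_u|$ is bounded, because $db$ is bounded on the support of $\chi$. At good points, Lemma 1 gives
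$$
|D_u|=J\,\bigl|(db|_\tau)^{-1}\bigr|=\bigl(\sqrt{\lambda_0}+o(1)\bigr)J .
$$
Using $b_*(Jm_i)=\operatorname{vol}$ and $|J|\le c^{-n}$, I conclude that
$$
b_*(|D|\,m_i)\le\bigl(\sqrt{\lambda_0}+o(1)\bigr)\operatorname{vol}+C\,b_*m_i'.\tag4
$$

Next I smooth $U_i$. Fix a smooth radial probability density supported in the Euclidean unit ball. For small $r$, let $k_r(x,y)\operatorname{vol}(y)$ be its image under $v\mapsto\exp_x(rv)$. The kernel $k_r$ is symmetric. Differentiating its definition in $x$ and in $r$ gives
$$
d_xk_r(Y)=-\operatorname{div}_y(k_r\,\mathcal JY),\qquad \partial_rk_r=-\operatorname{div}_y(k_rW).
$$
Here $\mathcal JY$ is the value at $y$ of the Jacobi field from $x$ with initial value $Y$ and zero initial derivative, and $W=\nabla_y\,d(x,y)^2/2r$. On the support of $k_r$, one has $\|\mathcal J\|\le\cosh2r$ and $|W|\le1$.

Set $U_{i,r}(x)=\int k_r(x,y)U_i(y)$. The first identity, with (3) and (4), gives
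$$
|dU_{i,r}|\le\cosh(2r)\Bigl(\sqrt{\lambda_0}+o(1)+Cr^{-n}\sqrt{\epsilon_i}\Bigr).
$$
The second gives $\int_M|\partial_rU_{i,r}|\le C$, and hence
$$
\int_M|U_{i,r}-U_i|\le Cr.\tag5
$$
Choose $r_i\to0$ so slowly that $r_i^{-n}\sqrt{\epsilon_i}\to0$, and set $F_i=U_{i,r_i}$. Then $F_i$ is smooth and equivariant, and $\sup|dF_i|^2\le\lambda_0+o(1)$.

It remains to compare $F_i$ with the cycle. For almost every $x\in M$, the number $N(x)$ of points in its fiber, counted with multiplicity, is at least $1$. Moreover,
$$
\int_M(N-1)=\int(|J|-J)\,dm_i\longrightarrow0 .
$$
The set of $x$ whose fiber contains a point which is not good has volume at most $\int|J|\,dm_i'$, which also tends to zero.

Let $M_i$ be the set of $x$ such that $N(x)=1$, the one point in the fiber is good, and $|F_i(x)-U_i(x)|\le\sqrt{r_i}$. By the above and (5), $\operatorname{Vol}(M\setminus M_i)\to0$. Let $G_i$ consist of the fibers over $M_i$, after discarding null sets. Then $m_i(G_i)\ge c^n\operatorname{Vol}(M_i)$, so the complement of $G_i$ has mass tending to zero. Every $u$ above $G_i$ satisfies
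$$
|u-F_i(b(u))|\le\sqrt{r_i}.\tag6
$$
The sets $M_i$ become dense and the $F_i$ are uniformly Lipschitz, so (6) implies that $|F_i|\to1$ uniformly. Theorem 1 now applies, and together with (6) it proves the lemma. $\square$

Since $\Xi$ is decreasing, taking the supremum over $\gamma$ in (1) gives
$$
\sup_{z,z'\in G_i}\bigl|\,d(z,z')-d_*(b(z),b(z'))\,\bigr|\longrightarrow0.\tag7
$$

### 2.4. The limit

By Wenger's theorem, it suffices to identify the limit $C_\infty$ of a convergent minimizing sequence. By [SW, Theorem 4.2], the spaces $C_i$ and $C_\infty$ embed isometrically into one complete separable metric space $\mathcal Z$, in which $C_i\to C_\infty$ in the flat norm.

Fix a smooth embedding $\iota:M\to\mathbb R^L$. The map $p=\chi\cdot(\iota\circ b)$ has bounded differential, so it is Lipschitz on $\mathcal S/\Gamma$. It agrees with $\iota\circ b$ near the good points. Since the Jacobians of both maps are bounded,
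$$
\mathbf M\bigl(p_\#C_i-\iota_\#[M]\bigr)\le C\sqrt{\epsilon_i}.
$$

Extend $p$ from $\operatorname{spt}C_i$ to a map $p_i:\mathcal Z\to\mathbb R^L$, keeping the sup norms and Lipschitz constants bounded. After passing to a subsequence, $p_i$ converges pointwise to a Lipschitz map $p_\infty$. Now $(p_i)_\#(C_i-C_\infty)$ tends to zero in the flat norm, and $(p_i)_\#C_\infty$ tends weakly to $(p_\infty)_\#C_\infty$. Therefore
$$
(p_\infty)_\#C_\infty=\iota_\#[M].\tag8
$$

Let $z\in\operatorname{spt}C_\infty$. By lower semicontinuity of mass, each open ball about $z$ has $m_i$-measure bounded below for large $i$. So there are points $z_i\in G_i$ converging to $z$. Then $\iota(b(z_i))=p_i(z_i)\to p_\infty(z)$. Thus $b(z_i)$ converges to a point $\varphi(z)\in M$, and $p_\infty=\iota\circ\varphi$ on $\operatorname{spt}C_\infty$.

By (7), the map $\varphi:\operatorname{spt}C_\infty\to(M,d_*)$ preserves distances. By (8), it satisfies $\varphi_\#C_\infty=[M]$. Its image is closed and supports $[M]$, so it is all of $M$. Hence $\varphi$ is a current-preserving isometry, and Theorem 2 is proved.

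## 3. Minimal immersions into the Hilbert sphere

### 3.1. Tempered representations

Call an orthogonal representation $\rho$ of $\Gamma$ *tempered* if it is weakly contained in the regular representation. In other words, for any vectors $v_1,\dots,v_k$, the functions $\gamma\mapsto(\rho(\gamma)v_a,v_b)$ are simultaneous pointwise limits of the corresponding functions of vectors in $\ell^2(\Gamma,\ell^2)$. For such representations, the least volume can be attained, and one can ask by which maps.

**Theorem 3.** *Let $M$ be as in Theorem 2. Let $F$ be a smooth immersion of $X$ into the unit sphere of a tempered representation, equivariant under $\Gamma$. Then the induced metric on $M$ has volume at least $c^n\operatorname{Vol}(M)$. Equality holds if and only if*
$$
F=T\circ\Phi\circ\varphi,
$$
*where $\varphi$ is an equivariant diffeomorphism of $X$ and $T$ is a linear isometric map defined on the closed span of $\Phi(X)$.*

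### 3.2. Approximation

To prove this, take $\mathcal K=\ell^2$ and choose $\zeta\in C_c^\infty(X)$ whose $\Gamma$-translates sum to $1$. Approximating $\zeta F$ by maps of finite rank shows that $F$ is a $C^1$-limit of maps of the form
$$
x\longmapsto\sum_\gamma\sum_{a=1}^kf_a(\gamma^{-1}x)\,\rho(\gamma)v_a,\qquad f_a\in C_c^\infty(X).
$$
Replace the $v_a$ by approximating vectors in $\mathcal H$, and normalize. This gives smooth equivariant maps $F_i:X\to\mathcal S$ whose induced metrics converge uniformly to that of $F$, and such that $(F_i(x),F_i(y))\to(F(x),F(y))$ locally uniformly. The volume bound now follows from §2.2.

Suppose that equality holds. Then the cycles $C_i=(F_i)_\#[M]$ are minimizing. The mass measure of $C_i$ is at most the image of the volume measure induced by $F_i$. So the set $\Lambda_i\subset X$ of points which $F_i$ maps above $G_i$ has asymptotically full measure in $M$, and therefore becomes dense. Put $\varphi_i=b\circ F_i$. By Lemma 2,
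$$
(F_i(x),F_i(y))-\Xi\bigl(d(\varphi_i(x),\varphi_i(y))\bigr)\longrightarrow0
$$
uniformly on $\Lambda_i\times\Lambda_i$.

It follows that the equivariant maps $\varphi_i|_{\Lambda_i}$ are asymptotically equicontinuous. In particular, for $x_i\in\Lambda_i$ tending to $o$, each generator of $\Gamma$ moves $\varphi_i(x_i)$ a bounded distance. As $\Gamma$ fixes no point of $\partial X$, the points $\varphi_i(x_i)$ stay bounded. So a subsequence converges to a continuous equivariant map $\varphi$ satisfying
$$
(F(x),F(y))=\bigl(\Phi(\varphi(x)),\Phi(\varphi(y))\bigr).
$$

An equivariant map of $X$ to itself has degree one on $M$, and so is onto. The last equation therefore gives $F=T\circ\Phi\circ\varphi$. Since $\Phi$ is an embedding, $\varphi$ is smooth. It is a local isometry from the complete metric induced by $F$ to $c^2g$, so it is a diffeomorphism. The converse is clear, and Theorem 3 is proved.

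### 3.3. Non-uniqueness

One might hope to deduce Theorem 3 from the induced metric and the minimal surface equation alone. This is impossible when $n\ge3$, as the dimension count of [DW] and [Br2, §3.6] shows once it is adapted to negative curvature.

Realize real hyperbolic space as the hyperboloid $x_0^2-|x'|^2=1$. Then $\Phi(x)=(x_0-x'\cdot\eta)^{-h/2}$, where $\eta\in S^{n-1}$. The derivatives of $\Phi$ at $o$ of order at most $m$ span the space $W_m$ of polynomials in $\eta$ of degree at most $m$. Its dimension is of order $m^{n-1}$.

Write $\Xi(d(o,x))=\phi(x_0)$, so that
$$
(x_0^2-1)\phi''+nx_0\phi'+\lambda_0\phi=0.
$$
For $w\in W_m$, the function $(\Phi,w)$ is a combination of $\phi,\dots,\phi^{(m)}$ with polynomial coefficients of degree at most $m$. By the differential equation, this function and its derivatives along Killing fields have the form
$$
(x_0^2-1)^{-m-1}(P_1\phi+P_2\phi'),
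$$
where $P_1$ and $P_2$ are polynomials of degree $O(m)$. The products of two such functions span a space of dimension $O(m^n)$.

Thus, for a symmetric operator $A$ on $W_m$, extended by zero, the equations
$$
(A\Phi,\Phi)=0,\qquad (A\,d\Phi,d\Phi)=0
$$
impose $O(m^n)$ linear conditions. The number of unknowns is of order $m^{2n-2}$. Since $n\ge3$, there are non-zero solutions for large $m$.

For a small solution $A$, the map $(I+A)^{1/2}\Phi$ is an isometric immersion of $(X,c^2g)$ into the unit sphere. It is an eigenfunction of the Laplacian, so it is minimal. Its inner products are not given by $\Xi$, so it is not congruent to $\Phi$. By Theorem 3, it cannot be equivariant under any tempered representation of $\Gamma$.

### 3.4. Other manifolds

I have not treated quotients of the Cayley plane, for which the formula for $K_u$ and inequality (2) of §2 take a different form. Song [S1] also sketches a proof of intrinsic uniqueness for all closed oriented $3$-manifolds. The argument of §1.4 suggests that distinct hyperbolic pieces lie at distance $\pi/2$ from one another in the limit, but I have not proved this.
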